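\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\PP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\red}[1]{\leq^{\PP}_{#1}}
\newcommand{\nured}[1]{\leq^{\PP/\poly}_{#1}}
\newcommand{\notnured}[1]{\not\leq^{\PP/\poly}_{#1}}
\newcommand{\rM}{\mathrm{m}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\rtt}{\mathrm{tt}}
\newcommand{\rbtt}{\mathrm{btt}}
\newcommand{\rdtt}{\mathrm{dtt}}
\newcommand{\rctt}{\mathrm{ctt}}
\newcommand{\hy}{\mbox{-}}

\title{\bf Polynomial-Time Reducibilities Differ on NP\\
Unless the Polynomial Hierarchy Collapses}
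\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Problems in NP are compared by several kinds of polynomial-time reductions. Ladner, Lynch, and Selman (1975) asked whether these kinds differ in power on NP. Earlier separations assume hardness of tally or exponential-time problems, or hardness on almost all inputs. We show that it is enough to assume that the polynomial hierarchy does not collapse.

If $\NP\not\subseteq\coNP/\poly$, then there is a single set $B\in\NP$ with the following properties.
\begin{enumerate}
\item Some set in NP reduces to $B$ with two disjunctive queries, but has no many-one reduction to $B$. Thus Cook and Karp reducibility differ on NP.
\item For every $k$, some set in NP reduces to $B$ with $k+1$ nonadaptive queries, but not with $k$ adaptive queries. Here $k$ may also grow as fast as $N^{1-\delta}$ on inputs of length $N$.
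\item Some set in NP reduces to $B$ with two rounds of queries, but has no truth-table reduction to $B$.
\end{enumerate}

All three separations hold even if the weaker reduction receives polynomial advice. We also show that a strengthened form of the first separation is equivalent to $\NP\not\subseteq\coNP/\poly$.
\end{abstract}

\section{Introduction}

Reducibility is the basic way to compare computational problems. A many-one reduction asks one question and returns the answer. A truth-table reduction asks many questions at once, and a Turing reduction chooses each question after seeing the earlier answers. Ladner, Lynch, and Selman \cite{LLS75} proved that many-one, bounded truth-table, truth-table, and Turing reducibility are all different on exponential time. They asked whether the same is true on NP. A hypothesis is needed, since all nontrivial sets in NP are many-one equivalent if $\PP=\NP$. They conjectured that $\PP\neq\NP$ suffices to separate Turing from many-one reducibility on NP.

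Selman \cite{Sel79} obtained that separation from $\mathrm{E}\neq\mathrm{NE}\cap\mathrm{coNE}$, which gives a hard tally set in $\NP\cap\coNP$. Longpr\'e and Young \cite{LY90} showed that Turing reductions between NP sets can be faster than many-one reductions by any fixed polynomial. Lutz and Mayordomo \cite{LM96} assumed that NP does not have p-measure 0. They separated $k$ queries from $k+1$ queries on NP, and also Turing completeness from many-one completeness.

Later work concentrated on complete sets. Bounded-query completeness notions were separated under a genericity hypothesis \cite{AB00}. Turing completeness was separated from truth-table completeness under a hypothesis on machines accepting $0^*$ \cite{PS02} and under the measure hypothesis \cite{HP07}. Gu, Hitchcock, and Pavan \cite{GHP10} separated Turing from many-one completeness using subexponentially secure one-way permutations together with a hard tally set. Mandal, Pavan, and Venugopalan \cite{MPV14} used a worst-case hypothesis on double-exponential time. None of these hypotheses is known to follow from the polynomial hierarchy being infinite.

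Hitchcock and Shafei \cite{HS18} compared queries with advice. In their Theorem~4.1, they use a random set in $\NP\cap\coNP$ to split $\SAT$ into two halves, so that the OR of two queries recovers it. A many-one reduction must manage with one query. That query points backward, collides with another query, or points forward. In each case the reduction reveals bits of the random set, and it reveals enough of them to pay for guessing a fixed polynomial amount of advice.

Our proofs also turn an overly economical reduction into information about a hard set, but by different means. First, we rule out forward queries by leaving long gaps in the oracle. Second, we extract the information as nondeterministic certificates instead of bets. The hard set can then be $\SAT$ itself, and any polynomial amount of advice is absorbed into the circuit that checks the certificates. The only hypothesis left is $\NP\not\subseteq\coNP/\poly$, which holds unless the polynomial hierarchy collapses to its third level \cite{Yap83}.

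This answers the question of Ladner, Lynch, and Selman for all four reducibilities, under the usual assumption on the hierarchy. To our knowledge, no two of the four had been separated on NP under that assumption. We do not prove their conjecture from $\PP\neq\NP$ alone. Also, our oracle $B$ is not NP-complete, so we do not separate completeness notions.

\paragraph*{A Set with Isolated Hard Lengths.}
In Section~\ref{sec:gaps} we restrict $\SAT$ to a thin set of lengths, chosen by Ladner's looking-back method \cite{Lad75}. Infinitely often, a length $n$ in this set is hard for nondeterministic refutation, and the next length in the set is beyond the reach of a given reduction. Each query of that reduction then carries only $n$ bits, even if its input is much longer.

\paragraph*{Separating $k+1$ Queries from $k$ Queries.}
In Section~\ref{sec:queries} we consider the OR of $k+1$ formulas of length $n$. A reduction with $k$ queries replaces $k+1$ unsatisfiable formulas by $k$ unsatisfiable formulas of the same length. This step can be repeated, which compresses a long OR. The covering argument of Fortnow and Santhanam \cite{FS11} then gives short refutations.

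\paragraph*{Separating Turing Reducibility from Truth-Table Reducibility.}
Section~\ref{sec:adaptive} contains the main argument. A truth-table reduction can ask more queries than its input has bits, so compression no longer applies. We let the answers to a first round of queries select one formula from an exponentially large pairwise independent family. If the distribution of a random query of the reduction hardly depends on the selected formula, then a protocol of Feigenbaum and Fortnow \cite{FF93} refutes that formula. If it does depend on it, then the reduction has revealed something about the first-round answers. An argument of Amir, Beigel, and Gasarch \cite{ABG03} turns this into short refutations as well.

\paragraph*{Hierarchy Theorems for Reducibilities on NP.}
In Section~\ref{sec:hierarchy} we combine the separations into strict hierarchies, with and without advice. We close by showing that our hypothesis is necessary for a stronger form of the first separation.

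\section{Preliminaries}

We write $A(x)=1$ if $x\in A$ and $A(x)=0$ otherwise. For a tuple $u=(u_1,\ldots,u_m)$ we put $A(u)=(A(u_1),\ldots,A(u_m))\in\bits^m$. The number of ones in a vector $b$ is $\|b\|$.

We use the reducibilities of \cite{LLS75}: many-one ($\red{\rM}$), truth-table ($\red{\rtt}$), and Turing ($\red{\rT}$). A disjunctive ($\rdtt$) reduction accepts when some query is in the oracle, and a conjunctive ($\rctt$) reduction accepts when all its queries are. A prefix $q$, as in $\red{q\hy\rT}$, allows at most $q(N)$ queries on inputs of length $N$. A bounded truth-table ($\rbtt$) reduction is a $k$-tt reduction for some constant $k$. The superscript $\PP/\poly$ means that the reduction also receives polynomially many bits of advice that depend only on the input length.

A nondeterministic circuit accepts an input if some setting of its auxiliary inputs makes it output 1. Size is the number of gates of fan-in two, and constants are free. Such circuits can be combined by AND, OR, majority, and existential quantification with polynomial overhead.

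We work with the padded set
\[
K=\{\phi10^j : \phi\in\SAT,\ j\ge0\}.
\]
It is NP-complete, it contains no string of the form $0^n$, and $K(x0)=K(x)$ for every $x$. Let $U_n=\bits^n\setminus K$, and let $\rho(n)$ be the least size of a nondeterministic circuit that accepts exactly $U_n$. The function $\rho$ is computable by exhaustive search. It is nondecreasing, because trailing inputs can be fixed to 0. It is polynomially bounded if and only if $\NP\subseteq\coNP/\poly$.

We use Hoeffding's inequality in the following form. The average of $r$ independent variables with values in $[0,Q]$ exceeds its expectation by $\gamma$ or more with probability at most $\exp(-2r\gamma^2/Q^2)$, and likewise for falling short.

The statistical distance of distributions $D$ and $D'$ is $\Delta(D,D')=\frac12\sum_z|D(z)-D'(z)|$. For their $r$-fold products we have \cite{SV03}
\begin{equation}\label{eq:product}
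1-2\exp\bigl(-r\Delta(D,D')^2/2\bigr)\ \le\ \Delta(D^r,D'^r)\ \le\ r\Delta(D,D').
\end{equation}
A deterministic circuit \emph{samples} the distribution of its output on a uniform input. The promise problem Statistical Difference has statistical zero-knowledge proofs \cite{SV03}, so it lies in $\mathrm{AM}\cap\mathrm{coAM}$ \cite{For87,AH91}. Fixing the verifier's coins gives the form that we need.

\begin{theorem}[\cite{SV03,For87,AH91}]\label{thm:sd}
There is a polynomial-size family of nondeterministic circuits with the following behavior. Given two circuits that sample $D$ and $D'$, it accepts if $\Delta(D,D')\le1/3$ and rejects if $\Delta(D,D')\ge2/3$.
\end{theorem}

\section{A Set with Isolated Hard Lengths}\label{sec:gaps}

Let $G$ be a set of integers. We call $n\in G$ \emph{$e$-isolated} if $G$ has no element in the interval $(n,n^e]$. The hypothesis $\NP\not\subseteq\coNP/\poly$ gives infinitely many hard lengths, but it does not say where they are. We find them by looking back, as in \cite{Lad75}.

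\begin{lemma}\label{lem:gaps}
If $\NP\not\subseteq\coNP/\poly$, then there is a set $G$ with $\{0^n:n\in G\}\in\PP$ such that, for all constants $d$ and $e$, infinitely many $e$-isolated $n\in G$ satisfy $\rho(n)>n^d$.
\end{lemma}

\begin{proof}
For $a\ge2$ and $i\ge1$, let $S(a,i)$ be the procedure that examines the numbers $n=a^{(i+1)^l}$ for $l=0,1,2,\ldots$ and halts at the first one with $\rho(n)>n^i$.

This procedure halts. Indeed, for every $n'\ge a$ there is a number $n$ of this form with $n'\le n\le (n')^{i+1}$. If the procedure ran forever, we would have $\rho(n')\le\rho(n)\le(n')^{i(i+1)}$ for all $n'\ge a$, contrary to the hypothesis.

Put $a_1=2$. Given $a_i$, let $t_i$ be the number of steps taken by $S(a_i,i)$. Stage $i$ puts into $G$ the numbers
\[
a_i^{(i+1)^l}\qquad(0\le l\le t_i),
\]
and we set $a_{i+1}=a_i^{(i+1)^{t_i+1}}$. If $n$ belongs to stage $i$, then the next element of $G$ is $n^{i+1}$, so $n$ is $i$-isolated. The procedure spends at least one step on each number, so the number at which $S(a_i,i)$ halts belongs to stage $i$. This number $n$ is at least $2^i$ and satisfies $\rho(n)>n^i$. Letting $i$ range over the integers above $\max(d,e)$ gives the stated property.

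To decide whether $n\in G$, generate the elements of $G$ in increasing order until $n$ is reached or passed. After producing $a_i^{(i+1)^l}$, simulate $S(a_i,i)$ for $l$ steps to learn whether the stage has ended. Each element is at least the square of the previous one, so $i$, $l$, and the number of elements generated are all $O(\log n)$. The time is polynomial in $n$.
\end{proof}

Whenever we assume $\NP\not\subseteq\coNP/\poly$, we fix this $G$ and put
\[
B=\{x\in K:|x|\in G\}.
\]
Then $B\in\NP$, and $B$ is neither empty nor $\bits^*$. It agrees with $K$ at every length in $G$.

Suppose that $n$ is $e$-isolated and that $z$ has length at most $n^e$. If $|z|\in G$, then $|z|\le n$. So we may define
\[
\widehat z=\begin{cases}z0^{\,n-|z|}&\text{if }|z|\in G,\\ 0^n&\text{otherwise.}\end{cases}
\]
This string is computable in time polynomial in $n$, and
\begin{equation}\label{eq:local}
|\widehat z|=n\quad\text{and}\quad K(\widehat z)=B(z).
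\end{equation}
Thus a reduction to $B$ that runs in time $n^e$ may be treated as asking $K$ about strings of length exactly $n$.

Both separations below follow the same outline. We assume that a reduction exists and deduce that $\rho(n)$ is bounded by a polynomial for all large $e$-isolated $n$. This contradicts Lemma~\ref{lem:gaps}. The polynomial, and the meaning of ``large'', may depend on the reduction.

\section{Separating $k+1$ Queries from $k$ Queries}\label{sec:queries}

Lutz and Mayordomo \cite{LM96} showed under the measure hypothesis that an extra query helps on NP. We obtain this from $\NP\not\subseteq\coNP/\poly$, and against reductions that are adaptive and nonuniform.

A \emph{$k$-compressor} at length $n$ is a nondeterministic circuit $V$ with inputs $X\in(\bits^n)^{k+1}$ and $Y\in(\bits^n)^k$ such that:
\begin{enumerate}
\item[(V1)] if $V$ accepts $(X,Y)$ and $Y\in U_n^k$, then $X\in U_n^{k+1}$;
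\item[(V2)] for every $X\in U_n^{k+1}$, there is a $Y\in U_n^k$ such that $V$ accepts $(X,Y)$.
\end{enumerate}
The next lemma iterates a compressor and then applies the covering argument of \cite{FS11}. Versions of that argument for oracle queries and for nondeterministic compression appear in \cite{BH08,DvM14}.

\begin{lemma}\label{lem:compress}
Let $n\ge2$ and $k\ge1$. If there is a $k$-compressor of size $s$ at length $n$, then $\rho(n)\le(nks)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $t=nk$. A \emph{derivation} starts with a list of $t$ strings of length $n$. In each step it replaces the first $k+1$ entries $X$ of the current list by a tuple $Y$ such that $V$ accepts $(X,Y)$. After $t-k$ steps there are $k$ entries left, which form the \emph{result}. A derivation can be guessed and checked with $t-k$ copies of $V$. By (V1), if the result is in $U_n^k$, then the starting list is in $U_n^t$. By (V2), every list in $U_n^t$ has a derivation whose result is in $U_n^k$.

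Say that $Y\in U_n^k$ \emph{covers} $x$ if some list containing $x$ has a derivation with result $Y$. Only members of $U_n$ can be covered.

Let $W\subseteq U_n$ be nonempty. Assign to each list in $W^t$ one of its results in $U_n^k$. There are at most $2^{nk}=2^t$ possible results, so some $Y$ is assigned to at least $(|W|/2)^t$ lists. These lists must involve at least $|W|/2$ different strings. Hence $Y$ covers at least half of $W$.

Starting from $W=U_n$ and removing the covered strings each time, we obtain at most $n+1$ tuples that together cover $U_n$. A circuit with these tuples built in accepts $x$ if it can guess a list containing $x$ and a derivation ending in one of them. It accepts exactly $U_n$.
\end{proof}

\begin{theorem}\label{thm:queries}
Assume $\NP\not\subseteq\coNP/\poly$. Let $q(N)\ge1$ be computable in time polynomial in $N$, with $q(N)=O(N^{1-\delta})$ for some $0<\delta\le1$. Then there is a set $A_q\in\NP$ such that
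\[
A_q\red{(q+1)\hy\rdtt}B\qquad\text{and}\qquad A_q\notnured{q\hy\rT}B .
\]
\end{theorem}

\begin{proof}
Fix an integer $a>1/\delta$ and write $k=q(n^a)$. There is an $n_0$ such that $(k+1)n\le n^a$ for all $n\ge n_0$. Let $A_q$ consist of the strings of length $n^a$, for $n\ge n_0$, in which at least one of the first $k+1$ blocks of $n$ bits belongs to $B$. Then $A_q\in\NP$, and querying the blocks is a disjunctive reduction to $B$ with $q(N)+1$ queries.

Suppose that $A_q\nured{q\hy\rT}B$. Choose $e$ so that the reduction runs in time $n^e$ on inputs of length $n^a$ for all large $n$. Let $n$ be large and $e$-isolated, and fix the advice for length $n^a$. We regard $X\in(\bits^n)^{k+1}$ as an input of length $n^a$ by appending zeros. Since $n\in G$, this input is outside $A_q$ exactly when $X\in U_n^{k+1}$.

On input $(X,Y)$, the circuit $V$ guesses at most $k$ oracle answers and runs the reduction on $X$ with these answers. It accepts if all of the following hold.
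\begin{enumerate}
\item The reduction rejects within $n^e$ steps.
\item For every query $z$ answered yes, $V$ has guessed a witness for $\widehat z\in K$.
\item For every query $z$ answered no, $\widehat z$ is an entry of $Y$.
\end{enumerate}
If $V$ accepts and $Y\in U_n^k$, then all guessed answers are correct by \eqref{eq:local}. So the true computation rejects, and $X\in U_n^{k+1}$. This proves (V1). For (V2), use the true answers, and let $Y$ list the strings $\widehat z$ for the queries answered no, filled up with copies of $0^n$.

Thus $V$ is a $k$-compressor of polynomial size. By Lemma~\ref{lem:compress}, $\rho$ is polynomially bounded on the large $e$-isolated lengths. This contradicts Lemma~\ref{lem:gaps}.
\end{proof}

The case $q=1$ separates Cook reducibility from Karp reducibility on NP. It also separates disjunctive from conjunctive reducibility.

\begin{corollary}\label{cor:two}
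If $\NP\not\subseteq\coNP/\poly$, then there is a set $A\in\NP$ such that $A\red{2\hy\rdtt}B$, but $A\notnured{\rM}B$ and $A\notnured{\rctt}B$.
\end{corollary}

\begin{proof}
Take $A=A_1$. A many-one reduction makes one query, so Theorem~\ref{thm:queries} excludes it. Given a conjunctive reduction, let $V$ accept $(X,Y)$ if the single entry of $Y$ equals $\widehat z$ for some query $z$ made on input $X$. By \eqref{eq:local} this is a $1$-compressor, and we reach the same contradiction.
\end{proof}

\section{Separating Turing Reducibility from Truth-Table Reducibility}\label{sec:adaptive}

Pavan and Selman \cite{PS02} and Hitchcock and Pavan \cite{HP07} separated adaptive from nonadaptive reductions on NP using almost-everywhere hardness. We show that worst-case hardness for nondeterministic circuits is enough, and that one extra round of queries already makes the difference.

An \emph{$m$-comparator} at length $n$ is a nondeterministic circuit $R$ with inputs $u\in(\bits^n)^m$ and $b\in\bits^m$ such that, for every $u$:
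\begin{enumerate}
\item[(R1)] $R$ rejects $(u,K(u))$;
\item[(R2)] $R$ accepts $(u,b)$ for at least one $b$.
\end{enumerate}
So $R$ can always certify that some pattern of answers is wrong. The next lemma adapts an argument of Amir, Beigel, and Gasarch \cite{ABG03} on membership comparable sets. We give the proof because our comparators are nondeterministic.

\begin{lemma}\label{lem:comparator}
Let $m,n\ge1$. If there is an $m$-comparator of size $s$ at length $n$, then $\rho(n)\le(nms)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $R_m$ be the given comparator. We lower the arity for as long as we can. Suppose that $R_j$ is a $j$-comparator with $j\ge1$. For $v\in(\bits^n)^{j-1}$ and $z\in\bits^n$, say that $z$ \emph{extends} $v$ if $R_j$ accepts $\bigl((v,z),(b,K(z))\bigr)$ for some $b\in\bits^{j-1}$.

Suppose that there is a set $Z$ of at most $2mn$ strings such that every $v$ is extended by a member of $Z$. Let $R_{j-1}$, on input $(v,b)$, guess $z\in Z$ and run $R_j$ on $\bigl((v,z),(b,K(z))\bigr)$. The set $Z$ and its values under $K$ are built in. Property (R1) is inherited from $R_j$, and (R2) holds by the choice of $Z$. The new circuit contains a single copy of $R_j$ and $(mn)^{O(1)}$ further gates.

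When $j=1$, no string extends the empty tuple, by (R1). So the process stops at some $j\ge1$ for which no such $Z$ exists. At that point $R_j$ has size $s+(mn)^{O(1)}$.

For every distribution $\mu$ on $\bits^n$, there is now a $v$ with $\Pr_{z\sim\mu}[z\text{ extends }v]\le1/3$. Otherwise, $2mn$ independent samples from $\mu$ would all fail to extend a given $v$ with probability less than $(2/3)^{2mn}<2^{-mn}$. There are at most $2^{mn}$ tuples $v$, so some choice of samples would be a set $Z$ as above.

By the minimax theorem, there is a distribution on tuples $v$ such that each fixed $z$ extends a random $v$ with probability at most $1/3$. Draw $v_1,\ldots,v_r$ from it independently, where $r=18n+1$. A fixed $z$ extends at least half of them with probability at most $\exp(-r/18)<2^{-n}$. So we can fix $v_1,\ldots,v_r$ such that every $z$ extends fewer than half of them.

Let $P_l$ be the nondeterministic circuit that accepts $z$ if $R_j$ accepts $\bigl((v_l,z),(b,1)\bigr)$ for some $b$. Suppose that $z$ does not extend $v_l$. Then every pattern accepted for $(v_l,z)$ ends in $1-K(z)$, and by (R2) there is at least one such pattern. Hence $P_l$ accepts $z$ if and only if $z\in U_n$. The majority of $P_1,\ldots,P_r$ therefore accepts exactly $U_n$.
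\end{proof}

\begin{theorem}\label{thm:adaptive}
If $\NP\not\subseteq\coNP/\poly$, then there is a set $A\in\NP$ such that $A\red{\rT}B$ with two rounds of queries, but $A\notnured{\rtt}B$.
\end{theorem}

\begin{proof}
Put $m=5n$. An \emph{instance with parameter $n$} is a triple $(u,c,h)$, where $u\in(\bits^n)^m$, $c\in\{0,\ldots,m\}$, and $h:\mathbb{F}_2^m\to\mathbb{F}_2^n$ is an affine map, given by a matrix and a vector. We encode instances so that $n$ can be read from the encoding, and all instances with parameter $n$ have the same length, polynomial in $n$. Define
\[
A=\bigl\{(u,c,h)\ :\ \|B(u)\|>c,\ \text{ or }\ \|B(u)\|=c\text{ and }h(B(u))\in B\bigr\}.
\]
To decide $A$ with oracle $B$, query all entries of $u$, and then query $h(B(u))$.

The number $c$ is a short piece of advice carried by the instance. As in census arguments \cite{Mah82}, it puts $A$ in NP. Indeed, $(u,c,h)\in A$ if and only if one of the following holds:
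\begin{enumerate}
\item at least $c+1$ entries of $u$ are in $B$;
\item there is a $b$ with $\|b\|=c$ and $h(b)\in B$ such that $u_i\in B$ whenever $b_i=1$.
\end{enumerate}
When the first condition fails, the only possible $b$ in the second is $B(u)$.

Suppose that $A\nured{\rtt}B$. Choose $e$ so that the reduction runs in time $n^e$ on instances with parameter $n$, for all large $n$. Let $n$ be large and $e$-isolated, and fix the advice. By \eqref{eq:local}, we may assume that on input $(u,c,h)$ the reduction asks $K$ about strings
\[
z_1(u,c,h),\ \ldots,\ z_Q(u,c,h)\in\bits^n .
\]
By adding ignored queries $0^n$, we make $Q$ a power of two that depends only on $n$, with $Q\le2n^e$. The queries are computed by a polynomial-size circuit, and so is the decision of the reduction as a function of the instance and the answers. Since $n\in G$,
\begin{equation}\label{eq:embed}
A(u,c,h)=K(y)\qquad\text{whenever } c=\|K(u)\|\text{ and }h(K(u))=y.
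\end{equation}

We compare two distributions of a random query. In both, $j$ is uniform in $\{1,\ldots,Q\}$.
\begin{itemize}
\item $D_{u,c}$ is the distribution of $z_j(u,c,h)$ for a uniform affine map $h$.
\item For $b\in\bits^m$ and $y\in\bits^n$, $D_{u,b,y}$ is the distribution of $z_j(u,\|b\|,h)$ for $h$ uniform subject to $h(b)=y$.
\end{itemize}
For a uniform $n\times m$ matrix $M$, the map
\[
h_{M,b,y}(x)=M(x+b)+y
\]
is uniform subject to $h(b)=y$. So sampling circuits for both distributions can be constructed from $(u,b,y)$ in polynomial time, given the advice. Put
\[
\Delta(u,b,y)=\Delta\bigl(D_{u,b,y},\,D_{u,\|b\|}\bigr).
\]
These definitions make sense for every $b$, whether or not $b=K(u)$. The first claim says that a short query can depend noticeably on $h(b)$ for only a few $b$.

\begin{claim}\label{cl:few}
For all $u$ and $y$, at most $(m+1)2^{4n}$ vectors $b$ satisfy $\Delta(u,b,y)>2^{-n}$.
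\end{claim}

\begin{proof}
Fix $u$, $y$, and $c$. Consider real functions of a uniform affine map $h$, with inner product $\langle f,g\rangle=\Ex_h[f(h)g(h)]$. Define
\[
g_z(h)=\Pr_j[z_j(u,c,h)=z],\qquad f_b(h)=2^n\cdot\mathbf 1[h(b)=y]-1 .
\]
The values $h(b)$ are uniform and pairwise independent. Hence the functions $f_b$ are pairwise orthogonal, and $\langle f_b,f_b\rangle=2^n-1$. If $\|b\|=c$, then
\[
\langle g_z,f_b\rangle=D_{u,b,y}(z)-D_{u,c}(z).
\]
Since $0\le g_z\le1$, Bessel's inequality gives
\[
\sum_{\|b\|=c}\bigl(D_{u,b,y}(z)-D_{u,c}(z)\bigr)^2\ \le\ 2^n\langle g_z,g_z\rangle\ \le\ 2^nD_{u,c}(z).
\]
Sum this over the $2^n$ strings $z$. By the Cauchy--Schwarz inequality,
\[
\sum_{\|b\|=c}\Delta(u,b,y)^2\ \le\ 2^n\sum_{\|b\|=c}\ \sum_z\bigl(D_{u,b,y}(z)-D_{u,c}(z)\bigr)^2\ \le\ 2^{2n}.
\]
So at most $2^{4n}$ vectors of weight $c$ have $\Delta(u,b,y)>2^{-n}$. There are $m+1$ values of $c$.
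\end{proof}

\begin{claim}\label{cl:test}
There is a polynomial-size nondeterministic circuit $T$ that accepts $(u,b,y)$ if $\Delta(u,b,y)\le2^{-n}$ and rejects it if $\Delta(u,b,y)\ge1/(10Q)$.
\end{claim}

\begin{proof}
Construct samplers for the $400Q^2$-fold products of $D_{u,b,y}$ and $D_{u,\|b\|}$. In the first case, \eqref{eq:product} bounds their distance by $400Q^22^{-n}$, which is at most $1/3$ for large $n$. In the second case, their distance is at least $1-2\exp(-2)>2/3$. Apply Theorem~\ref{thm:sd}.
\end{proof}

Fix this $T$. Say that $u$ \emph{hides} $y$ if $T$ accepts $(u,K(u),y)$. The next claim is the counting protocol of Feigenbaum and Fortnow \cite{FF93}, with its coins fixed. Bogdanov and Trevisan \cite{BT06} also combine that protocol with a verified test on the distribution of the queries.

\begin{claim}\label{cl:refute}
For every $u$ there is a nondeterministic circuit $C_u$ that accepts exactly those $y\in U_n$ that $u$ hides. Its size is bounded by a polynomial in $n$ that does not depend on $u$.
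\end{claim}

\begin{proof}
Let $b=K(u)$ and $c=\|b\|$, and put $p=\Pr_{z\sim D_{u,c}}[z\in K]$. Let $w(M,y)\in[0,Q]$ be the number of indices $j$ with $z_j(u,c,h_{M,b,y})\in K$. Then
\[
\Ex_M\,w(M,y)=Q\cdot\Pr_{z\sim D_{u,b,y}}[z\in K].
\]
If $u$ hides $y$, then $\Delta(u,b,y)<1/(10Q)$, so this expectation is within $1/10$ of $Qp$.

Take $r=50(n+1)Q^2$ independent uniform matrices $M_1,\ldots,M_r$. For a fixed $y$, the average of the $w(M_l,y)$ differs from its expectation by more than $1/10$ with probability at most $2\exp(-(n+1))<2^{-n}$. So we can fix the matrices such that this happens for no $y\in\bits^n$. Then, whenever $u$ hides $y$,
\begin{equation}\label{eq:count}
r\left(Qp-\tfrac15\right)\ \le\ \sum_{l=1}^r w(M_l,y)\ \le\ r\left(Qp+\tfrac15\right).
\end{equation}

The circuit $C_u$ has $u$, $b$, the matrices, and the integer $\lceil r(Qp-\frac15)\rceil$ built in. On input $y$, it runs the reduction on the $r$ instances $(u,c,h_{M_l,b,y})$ and guesses all $rQ$ answers. It accepts if all of the following hold.
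\begin{enumerate}
\item $T$ accepts $(u,b,y)$.
\item For every answer yes, it has guessed a witness that the query is in $K$.
\item The total number of answers yes is at least $r(Qp-\frac15)$.
\item All $r$ runs reject.
\end{enumerate}

If $y\in U_n$ and $u$ hides $y$, then the true answers satisfy these conditions, by \eqref{eq:embed} and \eqref{eq:count}.

Conversely, suppose that $C_u$ accepts $y$. By the first condition $u$ hides $y$, so \eqref{eq:count} holds. By the second, every wrong answer is a no given to a member of $K$. By the third condition and the upper bound in \eqref{eq:count}, there are at most $2r/5$ wrong answers in total. Hence at least one of the $r$ runs has only correct answers. That run rejects, so $y\in U_n$ by \eqref{eq:embed}.
\end{proof}

We now consider two cases.

\medskip\noindent
\emph{Case 1: for every nonempty $W\subseteq U_n$, some $u$ hides at least half of $W$.}
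Starting from $W=U_n$ and removing the hidden strings each time, we find at most $n+1$ tuples $u$ such that each member of $U_n$ is hidden by one of them. The OR of their circuits $C_u$ accepts exactly $U_n$. So $\rho(n)$ is at most a polynomial in $n$.

\medskip\noindent
\emph{Case 2: there is a nonempty $W\subseteq U_n$ such that every $u$ hides less than half of $W$.}
Draw $y_1,\ldots,y_{mn}$ independently and uniformly from $W$. A fixed $u$ hides all of them with probability less than $2^{-mn}$, and there are $2^{mn}$ tuples $u$. So we can fix $y_1,\ldots,y_{mn}$ such that no $u$ hides all of them.

Let $R$ accept $(u,b)$ if $T$ accepts $(u,b,y_i)$ for every $i$. By the choice of the $y_i$, the circuit $R$ rejects $(u,K(u))$ for every $u$. By Claims~\ref{cl:few} and~\ref{cl:test}, for each $u$ it rejects at most
\[
mn(m+1)2^{4n}<2^{5n}=2^m
\]
vectors $b$, since $n$ is large. So it accepts at least one. Thus $R$ is an $m$-comparator of polynomial size. By Lemma~\ref{lem:comparator}, $\rho(n)$ is again at most a polynomial in $n$.

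\medskip
In both cases the polynomial depends only on the reduction. Hence $\rho$ is polynomially bounded on the large $e$-isolated lengths, which contradicts Lemma~\ref{lem:gaps}.
\end{proof}

\section{Hierarchy Theorems for Reducibilities on NP}\label{sec:hierarchy}

All the separations above use the same oracle $B$, so they combine into one hierarchy. For a reducibility $r$, let $\mathcal N_r=\{A\in\NP:A\red{r}B\}$.

\begin{theorem}\label{thm:hierarchy}
If $\NP\not\subseteq\coNP/\poly$, then
\[
\mathcal N_{\rM}\subsetneq\mathcal N_{2\hy\rtt}\subsetneq\mathcal N_{3\hy\rtt}\subsetneq\cdots\subsetneq\mathcal N_{\rbtt}\subsetneq\mathcal N_{\rtt}\subsetneq\mathcal N_{\rT},
\]
and $\mathcal N_{k\hy\rT}\subsetneq\mathcal N_{(k+1)\hy\rT}$ for every $k\ge1$. All these inclusions remain strict if the reductions receive polynomial advice.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:queries} with constant $q$ separates the bounded levels from one another, and hence from $\mathcal N_{\rbtt}$. Next take $q(N)=\lceil\log_2(N+2)\rceil$. A reduction with a constant number of queries obeys this bound on all but finitely many inputs, and those inputs can be answered from a table. So $A_q\in\mathcal N_{\rtt}\setminus\mathcal N_{\rbtt}$. Theorem~\ref{thm:adaptive} gives the last step. In each case the stronger reduction is uniform and the weaker one is excluded even with advice.
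\end{proof}

Since $\NP\subseteq\coNP/\poly$ collapses the polynomial hierarchy to its third level \cite{Yap83}, we obtain the result stated in the title.

\begin{corollary}
Unless the polynomial hierarchy collapses to its third level, the reducibilities $\red{\rM}$, $\red{\rbtt}$, $\red{\rtt}$, and $\red{\rT}$ are pairwise different on $\NP$.
\end{corollary}

The separations can be placed inside a single Turing degree.

\begin{corollary}
If $\NP\not\subseteq\coNP/\poly$, then the $\NP$ sets that are Turing equivalent to $B$ fall into infinitely many many-one degrees and at least two truth-table degrees.
\end{corollary}

\begin{proof}
Let $\oplus$ denote the marked union. The sets $B\oplus A_k$ are in NP and are Turing equivalent to $B$. If $l>k$ and $B\oplus A_l\red{\rM}B\oplus A_k$, then $A_l$ reduces to $B$ with $k+1\le l$ queries, contrary to Theorem~\ref{thm:queries}. For the set $A$ of Theorem~\ref{thm:adaptive}, the set $B\oplus A$ is Turing equivalent to $B$ but is not truth-table reducible to $B$.
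\end{proof}

Finally, we ask how far the hypothesis could be weakened. A \emph{strong nondeterministic many-one reduction with advice} from $A$ to $C$ is a polynomial-size family of nondeterministic circuits with outputs, subject to two conditions. On every input $x$, at least one computation produces an output. Every output $z$ on input $x$ satisfies $C(z)=A(x)$. For these reductions our hypothesis is exactly what is needed.

\begin{proposition}
The following are equivalent.
\begin{enumerate}
\item $\NP\not\subseteq\coNP/\poly$.
\item There are sets $A,C\in\NP$, with $C\ne\emptyset$ and $C\ne\bits^*$, such that $A\red{2\hy\rdtt}C$, but $A$ has no strong nondeterministic many-one reduction with advice to $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume the first statement, and take $A=A_1$ and $C=B$. Suppose that such a reduction exists. At a large $e$-isolated length, for a suitable $e$, let $V$ accept $(X,Y)$ if some computation on $X$ outputs a string $z$ such that $\widehat z$ is the single entry of $Y$. By \eqref{eq:local} this is a $1$-compressor of polynomial size. Lemma~\ref{lem:compress} then contradicts Lemma~\ref{lem:gaps}.

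Conversely, assume $\NP\subseteq\coNP/\poly$, and let $A,C\in\NP$ with $C$ nontrivial. A nondeterministic circuit can guess a certificate for $x\in A$ or for $x\notin A$, and then output a fixed member or nonmember of $C$ accordingly.
\end{proof}

Our compressor argument applies equally to deterministic and nondeterministic reductions, with or without advice. A proof of the conjecture of Ladner, Lynch, and Selman from $\PP\neq\NP$ alone would have to make further use of the reductions being uniform and deterministic. That conjecture remains open.

\begin{thebibliography}{99}\small

\bibitem{AH91} W. Aiello and J. H{\aa}stad. Statistical zero-knowledge languages can be recognized in two rounds. \emph{J. Comput. Syst. Sci.} 42(3), 1991.

\bibitem{AB00} K. Ambos-Spies and L. Bentzien. Separating NP-completeness notions under strong hypotheses. \emph{J. Comput. Syst. Sci.} 61(3), 2000.

\bibitem{ABG03} A. Amir, R. Beigel, and W. Gasarch. Some connections between bounded query classes and non-uniform complexity. \emph{Inf. Comput.} 186(1), 2003.

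\bibitem{BT06} A. Bogdanov and L. Trevisan. On worst-case to average-case reductions for NP problems. \emph{SIAM J. Comput.} 36(4), 2006.

\bibitem{BH08} H. Buhrman and J. M. Hitchcock. NP-hard sets are exponentially dense unless $\coNP\subseteq\NP/\poly$. In \emph{Proc. CCC}, 2008.

\bibitem{DvM14} H. Dell and D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. \emph{J. ACM} 61(4), 2014.

\bibitem{FF93} J. Feigenbaum and L. Fortnow. Random-self-reducibility of complete sets. \emph{SIAM J. Comput.} 22(5), 1993.

\bibitem{For87} L. Fortnow. The complexity of perfect zero-knowledge. In \emph{Proc. STOC}, 1987.

\bibitem{FS11} L. Fortnow and R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. \emph{J. Comput. Syst. Sci.} 77(1), 2011.

\bibitem{GHP10} X. Gu, J. M. Hitchcock, and A. Pavan. Collapsing and separating completeness notions under average-case and worst-case hypotheses. In \emph{Proc. STACS}, 2010.

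\bibitem{HP07} J. M. Hitchcock and A. Pavan. Comparing reductions to NP-complete sets. \emph{Inf. Comput.} 205(5), 2007.

\bibitem{HS18} J. M. Hitchcock and H. Shafei. Nonuniform reductions and NP-completeness. arXiv:1801.05882, 2018.

\bibitem{Lad75} R. E. Ladner. On the structure of polynomial time reducibility. \emph{J. ACM} 22(1), 1975.

\bibitem{LLS75} R. E. Ladner, N. A. Lynch, and A. L. Selman. A comparison of polynomial time reducibilities. \emph{Theor. Comput. Sci.} 1(2), 1975.

\bibitem{LY90} L. Longpr\'e and P. Young. Cook reducibility is faster than Karp reducibility in NP. \emph{J. Comput. Syst. Sci.} 41(3), 1990.

\bibitem{LM96} J. H. Lutz and E. Mayordomo. Cook versus Karp--Levin: separating completeness notions if NP is not small. \emph{Theor. Comput. Sci.} 164, 1996.

\bibitem{Mah82} S. R. Mahaney. Sparse complete sets for NP: solution of a conjecture of Berman and Hartmanis. \emph{J. Comput. Syst. Sci.} 25(2), 1982.

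\bibitem{MPV14} D. Mandal, A. Pavan, and R. Venugopalan. Separating Cook completeness from Karp--Levin completeness under a worst-case hardness hypothesis. In \emph{Proc. FSTTCS}, 2014.

\bibitem{PS02} A. Pavan and A. L. Selman. Separation of NP-completeness notions. \emph{SIAM J. Comput.} 31(3), 2002.

\bibitem{SV03} A. Sahai and S. Vadhan. A complete problem for statistical zero knowledge. \emph{J. ACM} 50(2), 2003.

\bibitem{Sel79} A. L. Selman. P-selective sets, tally languages, and the behavior of polynomial time reducibilities on NP. \emph{Math. Systems Theory} 13, 1979.

\bibitem{Yap83} C. K. Yap. Some consequences of non-uniform conditions on uniform classes. \emph{Theor. Comput. Sci.} 26, 1983.

\end{thebibliography}

\end{document}
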